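\documentclass[10pt]{amsart}
\usepackage{amssymb, fullpage, enumitem, hyperref}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\FF}{\mathcal{F}}

\newtheorem{introtheorem}{Theorem}
\newtheorem{introproposition}[introtheorem]{Proposition}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{introdefinition}[introtheorem]{Definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

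\begin{document}

\title[Transcendence of simple geodesics]{Transcendence of simple geodesics on non-arithmetic hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11J81; Secondary 20H10, 57K20, 14P10}
\keywords{Simple geodesics, Fuchsian groups, Mahler's method, semi-algebraic sets}

\begin{abstract}
Simon, and then Maucourant and Simon, recently proved that the endpoint of a simple geodesic ray on an arithmetic hyperbolic surface is either a fixed point of the group or a transcendental number. We prove the same statement for every finitely generated Fuchsian group with algebraic entries. A version of Mahler's method shows that a counterexample would be fixed by a pseudo-Anosov map, and would spread out over an invariant semi-algebraic family of hyperbolic structures. A convexity argument at the Thurston boundary shows that there is no such family. We finish with an application to Sturmian continued fractions with algebraic partial quotients.
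\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $\HH$ be the upper half plane, and consider its quotient by the commutator subgroup of $\PSL(2,\Z)$, a once-punctured torus. The aperiodic simple geodesics on this torus are coded by Sturmian continued fractions (see \cite{Ser85}). By a theorem of Allouche, Davison, Queff\'elec, and Zamboni in \cite{ADQZ01}, their endpoints are transcendental.

In \cite{Sim26}, Simon extends this to all finite index subgroups of $\PSL(2,\Z)$, using the transcendence criterion of Bugeaud in \cite{Bug13}. Maucourant and Simon treat cocompact arithmetic groups in \cite{MS26}, where the history of the question can also be found. These proofs rest on Schmidt's subspace theorem, and arithmeticity is essential to them: it ensures that the height of a matrix is governed by its norm. For a general group over a number field, the other places also contribute to the height, and the approximations supplied by a simple geodesic need not be good enough. The same loss explains the growth hypotheses in the work of Bugeaud, Hubert, and Schmidt on Hecke groups, \cite{BHS13}.

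In this paper we settle the non-arithmetic case. No condition is placed on Galois conjugates or on denominators, and the only Diophantine inequality that we use is Liouville's.

\subsection*{Overview of the main results}

Let $\Gamma$ be a finitely generated, torsion-free, discrete subgroup of $\PSL(2,\R)$.

\begin{introdefinition}
A point $\xi$ of the limit set of $\Gamma$ is \textit{simple} if some geodesic ray ending at $\xi$ projects to a curve in $\Gamma\backslash\HH$ with no transverse self-intersection. It is \textit{aperiodic} if no non-trivial element of $\Gamma$ fixes it.
\end{introdefinition}

We count $\infty$ as an algebraic point of $\PP(\R)$. If $\Gamma$ has algebraic entries, then the fixed points of its non-trivial elements are algebraic. Our main result is that there are no other algebraic simple points.

\begin{introtheorem}\label{mainthm}
If $\Gamma$ has algebraic entries, then every aperiodic simple point of $\Gamma$ is transcendental.
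\end{introtheorem}

There are only finitely many arithmetic surfaces of a given topological type, whereas the surfaces covered by Theorem \ref{mainthm} are dense in moduli space. They include the finite covers of every hyperbolic triangle orbifold. A ray which crosses itself only finitely many times has a simple subray, so we get the following.

\begin{introcorollary}
Let $\Gamma$ be a torsion-free lattice with algebraic entries, and let $\xi$ be a real algebraic number which is neither a cusp nor a hyperbolic fixed point. Then a ray ending at $\xi$ crosses itself infinitely many times in every finite cover of $\Gamma\backslash\HH$.
\end{introcorollary}

The proof of Theorem \ref{mainthm} has an arithmetic half and a geometric half. We first reduce to the case where $\xi$ is an endpoint of a leaf of a minimal filling lamination $\lambda$. Let $\FF$ be the space of Fuchsian deformations $\rho:\Gamma\to\SL(2,\R)$ with the same boundary lengths as $\Gamma$, and let $\partial\rho(\xi)$ be the limit point of $\rho(\Gamma)$ corresponding to $\xi$ (see Section \ref{secdeform}). The arithmetic half says that one algebraic endpoint gives rise to a whole family.

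\begin{introproposition}\label{mainprop}
Assume that $\Gamma$ has algebraic entries and that $\xi=\infty$. Then $\lambda$ is the stable or unstable lamination of a pseudo-Anosov map. Furthermore, there is a semi-algebraic set $Y\subseteq\FF$, containing a sequence that converges to $\lambda$, such that $\partial\rho(\xi)=\infty$ for all $\rho\in Y$.
\end{introproposition}

We have no control over $Y$, which may have large codimension. The geometric half is a functional transcendence statement that does not need any.

\begin{introtheorem}\label{mainthm2}
Assume that $\lambda$ is the stable or unstable lamination of a pseudo-Anosov map. If $Y\subseteq\FF$ is semi-algebraic and $\partial\rho(\xi)=\infty$ for all $\rho\in Y$, then no sequence in $Y$ converges to $\lambda$.
\end{introtheorem}

In Section \ref{seclam}, we carry out the reduction, and cut a leaf into long pieces of boundedly many kinds. In Section \ref{seclift}, we express endpoints as power series in cross-ratios, and prove the form of Mahler's method that we need. Section \ref{secself} contains the proof of Proposition \ref{mainprop}, and Section \ref{secsemi} contains the proofs of Theorems \ref{mainthm2} and \ref{mainthm}. In Section \ref{secex}, we give explicit examples.

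\section{Simple geodesics and laminations}\label{seclam}

Fix a point $o\in\HH$. The letters $c,C$ denote positive constants, which may change from line to line.

\subsection{Reduction to a filling lamination}\label{secreduce}

Let $\xi$ be an aperiodic simple point. A simple ray ending at $\xi$ does not leave through a funnel or a cusp. It cannot make a deep excursion into a cusp without crossing itself, so it is bounded. Its accumulation set is then a compact geodesic lamination which the ray does not cross. By the structure theory of laminations (Section 4.2 of \cite{CEG87}), the ray is asymptotic to a half-leaf of a compact minimal lamination $\lambda$. As $\xi$ is aperiodic, $\lambda$ is not a closed geodesic.

Replace $\Gamma$ by the fundamental group of the subsurface filled by $\lambda$, choosing the conjugate that has $\xi$ as a limit point. This preserves the hypotheses of Theorem \ref{mainthm}. Until Section \ref{secex}, we therefore assume:
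\begin{itemize}
\item $\lambda$ is a compact minimal lamination without closed leaves, which fills $X=\Gamma\backslash\HH$;
\item $\ell\subset\HH$ is an oriented lift of a leaf of $\lambda$, and $\xi$ is its forward endpoint.
\end{itemize}
Note that every endpoint of a lift of a leaf of $\lambda$ is aperiodic.

\subsection{Deformations of the group}\label{secdeform}

Fix a lift $\rho_0:\Gamma\to\SL(2,\R)$ of the inclusion. Let $\mathcal{R}\subseteq\Hom(\Gamma,\SL(2,\CC))$ be the affine variety of representations with $\Tr^2\rho(g)=\Tr^2\rho_0(g)$ for all peripheral $g$.

\begin{definition}
Let $\FF$ be the set of $\rho\in\mathcal{R}(\R)$ whose action on $\HH$ is conjugate to that of $\rho_0$ by an orientation preserving bi-Lipschitz homeomorphism. Write $\partial\rho$ for the induced homeomorphism of limit sets, which is equivariant and preserves the cyclic order.
\end{definition}

Call an automorphism $\Psi$ of $\Gamma$ \textit{geometric} if it is induced by an orientation preserving homeomorphism of $X$ fixing every end. Such a $\Psi$ acts on the limit set. The map $\rho\mapsto\rho\circ\Psi$ is an automorphism of $\mathcal{R}$ which preserves $\FF$, and $\partial(\rho\circ\Psi)(\zeta)=\partial\rho(\Psi\zeta)$.

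Measured laminations are taken to be compactly supported, with no peripheral leaves, and $i(\cdot,\cdot)$ is the intersection number. A sequence $\rho_n\in\FF$ \textit{converges to} $\lambda$ if there are $t_n\to\infty$ and a non-zero transverse measure on $\lambda$ such that $t_n^{-1}\log\Tr^2\rho_n(\alpha)\to i(\lambda,\alpha)$ for all simple closed curves $\alpha$. We will use the following classical facts, for which see \cite{Kap01}, \cite{FLP79}, and \cite{Iva92}.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The set $\FF$ is open and closed in $\mathcal{R}(\R)$. If $W\subseteq\mathcal{R}$ is a complex submanifold, then $\rho\mapsto\partial\rho(\xi)$ extends holomorphically to a neighbourhood in $W$ of each point of $W\cap\FF$. (The latter is quasiconformal stability together with the $\lambda$-lemma of \cite{MSS83}.)
\item\label{F2} If $\rho_n\in\FF$, $t_n\to\infty$, and $t_n^{-1}\log\Tr^2\rho_n(g)$ has a finite limit for every $g\in\Gamma$, then this limit is $i(\mu,g)$ for a measured lamination $\mu$, possibly zero.
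\item\label{F3} There are finitely many simple closed curves whose intersection numbers determine every measured lamination.
\item\label{F4} If the stabilizer of $\lambda$ in the mapping class group is infinite, then it is virtually cyclic, and its elements of infinite order are pseudo-Anosov with $\lambda$ as their stable or unstable lamination.
\item\label{F5} If a geometric automorphism $\Phi$ represents such a pseudo-Anosov class, then the transverse measure on $\lambda$ is unique up to scale, and $\Phi$ multiplies it by an algebraic unit different from $1$, hence by an irrational number. Furthermore, $\rho_0\circ\Phi^n$ converges to $\lambda$ either as $n\to\infty$ or as $n\to-\infty$.
\end{enumerate}

\subsection{The cutting sequence}

Let $\tau\subset X$ be a short embedded geodesic arc which meets $\lambda$ transversally and has endpoints off $\lambda$. The arcs of $\lambda\setminus\tau$ fall into finitely many bands of parallel arcs. Call an oriented band a \textit{letter}, write $a^{-1}$ for the reverse of the letter $a$, and let $s$ be the number of letters.

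Let $\Omega$ be the set of points of $\tau\cap\lambda$ together with a direction along the leaf. It consists of two copies of an ordered Cantor set, one for each side of $\tau$, and an \textit{interval} will mean a clopen interval in one of these copies. Let $T:\Omega\to\Omega$ be the first return map, and let $\iota$ reverse the direction, so that $\iota T=T^{-1}\iota$. The \textit{word} of $e\in\Omega$ is $(a_n(e))_{n\in\Z}$, where $a_n(e)$ is the band leading from $T^{n-1}e$ to $T^ne$. Then $a_n(\iota e)=a_{1-n}(e)^{-1}$. Since leaves cross $\tau$, no word contains a factor $aa^{-1}$. Since endpoints of leaves are aperiodic, no word is eventually periodic.

For a factor $u$ of length $n$, the set $[u]=\{e:a_1(e)\cdots a_n(e)=u\}$ is an interval, which each of $T,\ldots,T^n$ maps monotonically onto an interval. For fixed $n$, the intervals $T^n[u]$ partition $\Omega$, and $ua$ is a factor if and only if $T^n[u]$ meets $[a]$. Call $u$ \textit{right special} if this happens for more than one $a$. Comparing the two partitions of $\Omega$ into intervals gives the standard bounds: there are at most $s$ right special factors of length $n$, and at most $sn$ factors of length $n$.

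Fix a lift $\tilde\tau$ of $\tau$ which meets $\ell$. From there on, $\ell$ crosses translates $g_0\tilde\tau,g_1\tilde\tau,\ldots$, where $g_0=1$. Let $e_j=T^je_0\in\Omega$ be the corresponding points, and write $a_j=a_j(e_0)$. The $g_j$ are distinct, $g_jo\to\xi$, and $g_{j-1}^{-1}g_j$ depends only on $a_j$. The distance between consecutive crossings is bounded above and below.

\subsection{Markers}

The next lemma is a variation on the marker lemma of Krieger \cite{Kri82}. The point is that the number of markers does not depend on $L$.

\begin{lemma}\label{lemmarker}
For every integer $L\geq1$, there is a union $M_L$ of at most $2s$ disjoint closed subarcs of $\tau$ with the following properties. The indices $j\geq 0$ for which $e_j$ lies on $M_L$ form an infinite sequence $m_0<m_1<\cdots$, and
\begin{enumerate}[label=(\roman*)]
\item $m_{k+s}-m_k>L$ for all $k$;
\item if $m\geq 0$ and $m'$ is the first of these indices with $m'\geq m$, then either $m'\leq m+2sL$, or the word $a_{m+2sL+1}\cdots a_{m'}$ has a period which is at most $L$.
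\end{enumerate}
\end{lemma}
\begin{proof}
Call $a_{1-L}(e)\cdots a_L(e)$ the \textit{central word} of $e$. For each right special factor $u$ of length $2L$, let $A_u=T^L[u]$ be the interval of points with central word $u$, and let $p_u$ be the least period of $u$. Define
\[B_u:=\begin{cases}A_u\setminus T^{-p_u}A_u, & \text{if $p_u\leq L$;}\\ A_u, & \text{otherwise.}\end{cases}\]
In the first case, $A_u\cap T^{-p_u}A_u$ is empty or equal to $T^L[u']$ for a longer factor $u'$. Thus $B_u$ is a union of at most two intervals. Choose $M_L$ so that the points of $\Omega$ lying on it are those of $\bigcup_u(B_u\cup\iota B_u)$.

For (i), it suffices to show that $e$ and $T^pe$ cannot both lie in $B_u\cup\iota B_u$ when $0<p\leq L$. If one is in $B_u$ and the other is in $\iota B_u$, then their central words are inverse to each other, so $a_{p+1-j}(e)=a_j(e)^{-1}$ for $1\leq j\leq p$. The middle of this range gives either a letter equal to its reverse or a factor $aa^{-1}$, and both are impossible. Otherwise, after applying $\iota$ if necessary, both points are in $B_u$. Then $a_{1-L}(e)\cdots a_{L+p}(e)$ has period $p$, and $p_u\leq p\leq L$. The Fine--Wilf theorem applied to $u$ gives $p_u\mid p$, so this longer word also has period $p_u$. Hence $T^{p_u}e\in A_u$, contradicting $e\in B_u$.

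For (ii), two of $e_m,\ldots,e_{m+2sL}$ have the same central word. If none of these central words were right special, then each would determine the next, and $(a_j)$ would be eventually periodic. Therefore $e_j\in A_u$ for some $u$ and some $m\leq j\leq m+2sL$. If $e_j\notin B_u$, then $e_{j+p_u}\in A_u$, and we repeat. By aperiodicity we reach an index $j'$ with $e_{j'}\in B_u$. Then $m'\leq j'$, and if $j'>j$, the word $a_{j+1}\cdots a_{j'}$ has period $p_u\leq L$.
\end{proof}

The indices $m_k$ depend on $L$, though we leave this out of the notation.

\section{Cross-ratios and Mahler's method}\label{seclift}

\subsection{Endpoints as power series}

Normalize the cross-ratio by
\[[a,b,c,d]:=\frac{(d-c)(b-a)}{(b-c)(d-a)},\]
so that $d\mapsto[a,b,c,d]$ sends $a,b,c$ to $\infty,1,0$. Let $x_0,x_1,\ldots\in\PP(\CC)$ be a sequence in which any four consecutive terms are distinct, and let $z_k=[x_k,x_{k+1},x_{k+2},x_{k+3}]$. Define
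\[f_z(t):=\frac{z(1-t)}{1-zt}.\]
For every $x\in\PP(\CC)$, we have
\begin{equation}\label{eqrec}
[x_0,x_1,x_2,x]=f_{z_0}\circ\cdots\circ f_{z_{k-1}}\left([x_k,x_{k+1},x_{k+2},x]\right).
\end{equation}
Indeed, the case $k=1$ is checked by taking $(x_0,x_1,x_2)=(\infty,1,0)$, and the rest follows by induction.

\begin{lemma}\label{lemseries}
Let $z$ be a finite tuple of variables, and let each of $z_0,z_1,\ldots$ be one of them. There is a power series $F\in\Z[[z]]$, convergent for $\|z\|_\infty<1/8$, such that in this region
\[|F(z)-f_{z_0}\circ\cdots\circ f_{z_{k-1}}(t)|\leq(2\|z\|_\infty)^k\quad\text{for all $k$ and all $|t|\leq1/4$.}\]
If a sequence $(x_k)$ as above has cross-ratios $z_k$ with $\|z\|_\infty<1/8$, then it converges to the point $x$ with $[x_0,x_1,x_2,x]=F(z)$.
\end{lemma}
\begin{proof}
For $|z_k|\leq1/8$, the map $f_{z_k}$ preserves the disc $|t|\leq1/4$. The identity
\[f_{z_k}(t)-f_{z_k}(t')=\frac{z_k(z_k-1)(t-t')}{(1-z_kt)(1-z_kt')}\]
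shows that it is $2|z_k|$-Lipschitz there. It also shows that each Taylor coefficient of $f_{z_0}\circ\cdots\circ f_{z_{k-1}}(0)\in\Z[[z]]$ is eventually constant in $k$. Take $F$ to be the uniform limit of these functions. The last claim follows from Equation \eqref{eqrec} with $x=x_{k+2}$.
\end{proof}

Let $\mathcal{K}$ be the compact set of endpoints of the lifts of leaves that meet $\tilde\tau$. It misses the endpoints of the geodesic containing $\tilde\tau$, so we can fix a point $\eta\in\PP(\Q)\setminus\mathcal{K}$.

\begin{lemma}\label{lemsmall}
Let $L$ be large, and let $0\leq j_0<j_1<j_2<j_3$ have consecutive differences greater than $L$. Then $g_{j_0}\eta,\ldots,g_{j_3}\eta,\xi$ are distinct, and
\[\left|[g_{j_0}\eta,g_{j_1}\eta,g_{j_2}\eta,x]\right|\leq e^{-cL}\quad\text{for $x\in\{g_{j_3}\eta,\xi\}$.}\]
\end{lemma}
\begin{proof}
Take coordinates in which $\ell$ runs from $\infty$ to $0$, and let it cross $g_j\tilde\tau$ at height $e^{-r_j}$. As $\eta\notin\mathcal{K}$, the orthogonal projection of $\eta$ to $g_j^{-1}\ell$ is at a bounded distance from $\tilde\tau$. Therefore $|g_j\eta|\asymp e^{-r_j}$ in these coordinates. Since $r_{j'}-r_j\geq c(j'-j)$ for $j'>j$, the five points are distinct, and both cross-ratios are $O(e^{r_{j_1}-r_{j_2}})$.
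\end{proof}

\subsection{Lifting a relation}

A sequence in an irreducible variety $V$ is \textit{generic} if every proper closed subset of $V$ contains only finitely many of its terms. Any sequence in a variety has a subsequence which is generic in an irreducible subvariety: take a minimal closed set containing infinitely many terms.

The following proposition is the auxiliary polynomial argument of Mahler \cite{Mah29}, phrased as a comparison of dimensions. Related statements are the lifting theorem for Mahler systems (see \cite{AF23}), and the theorem of Corvaja and Zannier on $S$-unit points in \cite{CZ05}. Let $h$ denote the logarithmic Weil height.

\begin{proposition}\label{proplift}
Let $K\subset\CC$ be a number field, and let $w_n\in K^m$ be a generic sequence in an irreducible variety $V\subseteq\CC^m$. Let $L_n\to\infty$, and assume that
\[\|w_n\|_\infty\leq e^{-cL_n},\qquad h(w_n)\leq CL_n.\]
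Let $H\in K[[w]]$ converge near $0$ and satisfy $L_n^{-1}\log|H(w_n)|\to-\infty$. Then, for infinitely many $n$, $H$ vanishes on a neighbourhood of $w_n$ in $V(\CC)$.
\end{proposition}
\begin{proof}
The variety $V$ is defined over $K$ and contains $0$. Let $I\subset K[w]$ be its ideal, let $d=\dim V$, and let $\mathfrak{m}$ be the maximal ideal of $K[[w]]$. For $P\in\CC[w]$, define
\[v(P):=\lim -L_n^{-1}\log|P(w_n)|\in[0,\infty],\]
where the limit is taken along a fixed non-principal ultrafilter. Then $v(PQ)=v(P)+v(Q)$ and $v(P+Q)\geq\min(v(P),v(Q))$. If $P$ vanishes to order $R$ at $0$, then $v(P)\geq cR$. Therefore $v$ extends to $\CC[[w]]$, with the same properties, by taking the limit over truncations. On convergent series it is still given by the displayed formula. In particular,
\[\mathfrak{p}:=\{G\in K[[w]]:v(G)=\infty\}\]
is a prime ideal which contains $I$ and $H$.

If $P\in K[w]\setminus I$ has degree at most $N$, then $P(w_n)\neq0$ for large $n$. Liouville's inequality gives $v(P)\leq C_1N$, with $C_1$ independent of $P$. Hence the polynomials of degree at most $N$, taken modulo $I$, inject into $K[[w]]/(\mathfrak{p}+\mathfrak{m}^R)$ for $R=\lfloor C_1N/c\rfloor+1$. The first space has dimension $\gg N^d$, and the second has dimension $O(R^{d'})$, where $d'$ is the Krull dimension of $K[[w]]/\mathfrak{p}$. Thus $d'\geq d$. As $K[[w]]/IK[[w]]$ has dimension $d$, the prime $\mathfrak{p}$ is minimal over $IK[[w]]$.

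Consequently, $GH^q\in IK[[w]]$ for some $q\geq1$ and some $G\notin\mathfrak{p}$. The ring $\CC[[w]]$ is flat over the ring $\CC\{w\}$ of convergent series, so the ideal $(I\CC[[w]]:H^q)$ is generated by $(I\CC\{w\}:H^q)$. The latter therefore contains a series $G'$ with $v(G')<\infty$. Now $G'H^q$ vanishes on a neighbourhood of $0$ in $V(\CC)$, and $G'(w_n)\neq0$ for infinitely many $n$.
\end{proof}

\section{Algebraic endpoints are self-similar}\label{secself}

In this section we prove Proposition \ref{mainprop}. Assume that $\xi=\infty$, and that $\rho_0$ has entries in a number field $K\subset\R$.

\subsection{Bounding the return times}

\begin{lemma}\label{lemtimes}
For each $k$, there is a constant $C_k$ such that $m_k\leq C_kL$ for all $L$.
\end{lemma}
\begin{proof}
Suppose that $a_{m+1}\cdots a_{m+n}$ has period $p<n$. The geodesics $g_m^{-1}\ell$ and $g_{m+p}^{-1}\ell$ both cross $\tilde\tau$, and then cross the same $n-p$ translates of it. Their endpoints $g_m^{-1}\xi$ and $g_{m+p}^{-1}\xi$ are thus at distance $O(e^{-c(n-p)})$ in $\PP(\R)$. They are distinct, as $\xi$ is aperiodic, and they are $K$-rational of height $O(m+p)$. Liouville's inequality gives $n\leq C(m+p)$.

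Combining this with Lemma \ref{lemmarker}(ii) gives $m_0\leq CL$ and $m_{k+1}\leq C(m_k+L)$.
\end{proof}

\subsection{Renormalization}

Collapse each arc of $M_L$ to a marked point. The resulting surface $X_L$ is homeomorphic to $X$, and the collapsing map identifies its fundamental group with $\Gamma$. The pieces of the leaf between consecutive indices $m_k$ become essential arcs between marked points, with embedded and pairwise disjoint interiors. As there are at most $2s$ marked points, these arcs fall into a bounded number of isotopy classes relative to the marked points. Choosing one arc from each class gives an embedded graph $G_L\subset X_L$ of bounded size.

Let $\tilde{G}_L$ be its preimage in the universal cover. Each vertex $v$ of $\tilde{G}_L$ comes from a unique translate $g\tilde\tau$, and we set $\theta_L(v):=g\eta$. The geodesic $\ell$ gives a path $v_0^L,v_1^L,\ldots$ in $\tilde{G}_L$, where $v_k^L$ comes from $g_{m_k}\tilde\tau$.

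There are finitely many embedded graphs of bounded size, up to orientation preserving homeomorphisms fixing the ends. After restricting $L$ to an infinite set, there is thus one graph $G\subset X$ with such homeomorphisms $(X,G)\to(X_L,G_L)$. Lift them to maps $\psi_L$ of universal covers, so that
\[\psi_L(bv)=\Psi_L(b)\psi_L(v)\quad\text{for all $b\in\Gamma$,}\]
where $\Psi_L$ is a geometric automorphism. Choose the lifts so that $\psi_L^{-1}(v_0^L)$ stays in a finite set. As $\tilde{G}$ is locally finite, we can restrict $L$ further to get a path $v_0,v_1,\ldots$ in $\tilde{G}$ such that
\begin{equation}\label{eqlimitpath}
\text{for each $k$,}\qquad\psi_L(v_k)=v_k^L\quad\text{for all large $L$.}
\end{equation}

\begin{lemma}\label{lemdistinct}
No automorphism occurs infinitely often among the $\Psi_L$.
\end{lemma}
\begin{proof}
Choose $s\leq k<k'$ and $b\in\Gamma$ with $v_{k'}=bv_k$. For large $L$, we have $\Psi_L(b)g_{m_k}=g_{m_{k'}}$, and in particular $\Psi_L(b)\neq1$. Since $m_k>L$, both $g_{m_k}o$ and $g_{m_{k'}}o$ tend to $\xi$ as $L\to\infty$. A value taken infinitely often by $\Psi_L(b)$ would therefore fix $\xi$.
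\end{proof}

Write $\rho_L:=\rho_0\circ\Psi_L$.

\begin{proposition}\label{proplocal}
There are a point $\zeta$ of the limit set, an irreducible subvariety $W_0\subseteq\mathcal{R}$, and an infinite set of $L$ for which the following hold. The sequence $\rho_L$ is generic in $W_0$, and each $\rho_L$ is a smooth point of $W_0$ with a neighbourhood in $W_0(\R)$ on which $\partial\rho(\zeta)=\infty$.
\end{proposition}
\begin{proof}
Consider the pairs $y=(\rho,\theta)$, where $\rho\in\mathcal{R}$ and $\theta$ is a $\rho$-equivariant map from the vertices of $\tilde{G}$ to $\PP(\CC)$. They form a variety over $K$, namely the product of $\mathcal{R}$ with one copy of $\PP$ for each vertex of $G$. It contains the $K$-points $y_L:=(\rho_L,\theta_L\circ\psi_L)$. Define
\[x_k(y):=\theta(v_{sk}),\qquad z_k:=[x_k,x_{k+1},x_{k+2},x_{k+3}],\qquad t:=[x_0,x_1,x_2,\infty].\]
By \eqref{eqlimitpath}, for each $k$ we have
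\begin{equation}\label{eqxk}
x_k(y_L)=g_{m_{sk}}\eta\quad\text{for all large $L$.}
\end{equation}

The quadruples $(v_{sk},v_{s(k+1)},v_{s(k+2)},v_{s(k+3)})$ fall into finitely many $\Gamma$-orbits, say all represented with $k\leq k_0$. Thus every $z_k$ is one of the functions in $z:=(z_0,\ldots,z_{k_0})$. For the same reason, the conditions that $x_0\neq\infty$ and that any four consecutive $x_k$ are distinct define a Zariski open set $Z$. The map $w:=(z,t)$ is regular on $Z$. By \eqref{eqxk} and Lemmas \ref{lemmarker}(i), \ref{lemsmall}, and \ref{lemtimes}, for large $L$ we have
\[y_L\in Z,\qquad\|w(y_L)\|_\infty\leq e^{-cL},\qquad h(w(y_L))\leq CL.\]

Let $F$ be the series of Lemma \ref{lemseries}, and let $H(z,t)=t-F(z)$. Fix $k$. For large $L$, Lemma \ref{lemsmall} shows that $[x_k,x_{k+1},x_{k+2},\infty]$ has absolute value at most $1/4$ at $y_L$. Equation \eqref{eqrec} and Lemma \ref{lemseries} then give $|H(w(y_L))|\leq(2e^{-cL})^k$. As $k$ is arbitrary, $L^{-1}\log|H(w(y_L))|\to-\infty$.

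Restrict $L$ so that $y_L$ is generic in an irreducible subvariety $W\subseteq Z$. Then $w(y_L)$ is generic in the Zariski closure of $w(W)$, and Proposition \ref{proplift} applies. After restricting $L$ again, we have $t=F(z)$ on a neighbourhood of $y_L$ in $W(\CC)$. By Lemma \ref{lemseries}, $x_k(y)\to\infty$ for all $y\in W(\CC)$ close to $y_L$.

Write $(v_{sk},v_{s(k+1)})=b_k(v,v')$, where $b_k\in\Gamma$ and $(v,v')$ is one of the pairs with $k\leq k_0$. Let $y=(\rho,\theta)\in W(\R)$ be close to $y_L$, so that $\rho\in\FF$ by \ref{F1}. The geodesic from $x_k(y)$ to $x_{k+1}(y)$ passes within a bounded distance of $\rho(b_k)o$, and both of its endpoints tend to $\infty$. Hence $\rho(b_k)o\to\infty$. It follows that $b_ko$ converges to a limit point $\zeta$ with $\partial\rho(\zeta)=\infty$. The $b_k$ do not depend on $y$ or $L$, so neither does $\zeta$.

Finally, let $W_0$ be the Zariski closure of the image of $W$ in $\mathcal{R}$. Both varieties are defined over $K$. By generic smoothness, for large $L$ the points $y_L$ and $\rho_L$ are smooth, and $W\to W_0$ is a submersion at $y_L$. The real points close to $y_L$ therefore cover a neighbourhood of $\rho_L$ in $W_0(\R)$.
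\end{proof}

\subsection{The invariant family}

We need the following theorem of Bell.

\begin{theorem}[\cite{Bel06}]\label{thmbell}
Let $\sigma$ be an automorphism of an affine variety in characteristic $0$, let $q$ be a point, and let $V$ be a closed subvariety. Then $\{n\in\Z:\sigma^n(q)\in V\}$ is the union of a finite set and finitely many two-sided arithmetic progressions.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{mainprop}]
Take $\zeta$ and $W_0$ from Proposition \ref{proplocal}. The equation $\partial\rho_L(\zeta)=\infty$ says that $\Psi_L\zeta=\xi$. Thus every $\Psi_L\Psi_{L'}^{-1}$ lies in the group $\Sigma$ of geometric automorphisms fixing $\xi$, and $\Sigma$ is infinite by Lemma \ref{lemdistinct}.

As $\xi$ is aperiodic, $\Sigma$ contains no non-trivial inner automorphism, so it embeds in the mapping class group. An element of $\Sigma$ sends $\lambda$ to a minimal lamination with a leaf asymptotic to $\ell$, which must be $\lambda$. By \ref{F4}, $\Sigma$ has a finite index subgroup generated by some $\Phi$ whose mapping class is pseudo-Anosov, with $\lambda$ as its stable or unstable lamination.

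Restrict $L$ so that $\Psi_L=\Phi^{n_L}\Psi$, with $\Psi$ fixed and the $n_L$ distinct. Then $\Psi\zeta=\xi$. After applying the automorphism $\rho\mapsto\rho\circ\Psi^{-1}$ of $\mathcal{R}$, we may assume that the conclusion of Proposition \ref{proplocal} holds with $\rho_L=\rho_0\circ\Phi^{n_L}$ and $\zeta=\xi$.

Let $\sigma(\rho)=\rho\circ\Phi$. By Theorem \ref{thmbell}, there is a progression $n'+N\Z$, containing infinitely many $n_L$, along which $\sigma^n(\rho_0)\in W_0$. These points are Zariski dense in $W_0$, whence $\sigma^N(W_0)=W_0$. The set of smooth real points of $W_0$ has finitely many connected components. They are semi-algebraic, and $\sigma^N$ permutes them. Let $Y$ be a component containing some $\rho_L$.

By \ref{F1}, $Y\subseteq\FF$, and $\rho\mapsto\partial\rho(\xi)$ is real analytic on the connected manifold $Y$. It is equal to $\infty$ near $\rho_L$, and therefore everywhere on $Y$. Some power $\sigma^{N'}$ with $N'\geq1$ preserves $Y$, so $Y$ contains $\rho_0\circ\Phi^n$ for all $n\in n_L+N'\Z$. By \ref{F5}, it contains a sequence converging to $\lambda$.
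\end{proof}

\section{Semi-algebraic families near the Thurston boundary}\label{secsemi}

No number theory is used in this section. We first perturb a sequence going to infinity in a semi-algebraic set, in such a way that growth rates of polynomials are convex in the perturbation. We then apply this to the bottom rows of the matrices $\rho(g_j)$.

\subsection{Perturbing a direction at infinity}

Call $\omega\in\R^r$ \textit{irrational} if its coordinates are linearly independent over $\Q$. The next lemma is in the spirit of Alessandrini's description of real logarithmic limit sets in \cite{Ale13}, and uses fractional power series as in \cite{McD95}.

\begin{lemma}\label{lemperturb}
Let $Y\subseteq\R^N$ be semi-algebraic, and let $f_1,\ldots,f_q$ be polynomials which are positive on $Y$. Suppose that $y_n\in Y$, $t_n\to\infty$, and $t_n^{-1}\log f_j(y_n)\to\kappa_j\in\R$, with the $\kappa_j$ not all zero. Then there is an open ball $U\subset\R^r$ with irrational centre $\omega_0$, and for each irrational $\omega\in U$ a path $y_\omega(t)\in Y$ defined for large $t$, with the following properties.
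\begin{enumerate}[label=(\roman*)]
\item Let $P$ be a real polynomial which does not vanish on all of the paths. Then
\[\chi_P(\omega):=\lim_{t\to\infty}t^{-1}\log|P(y_\omega(t))|\]
exists for all irrational $\omega\in U$, and is the restriction of a finite convex function on $U$.
\item Each $\chi_{f_j}$ is a linear form with rational coefficients, and $\chi_{f_j}(\omega_0)=\kappa_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Reorder so that $\kappa_1,\ldots,\kappa_r$ is a basis of the $\Q$-span of the $\kappa_j$. Set $\omega_0=(\kappa_1,\ldots,\kappa_r)$, and write $\kappa_j=\langle\nu_j,\omega_0\rangle$ with $\nu_j\in\Q^r$.

Let $\R^*$ be a non-principal ultrapower of $\R$, and let $\mathcal{O}\subset\R^*$ be the convex valuation ring of sequences $(u_n)$ with $\lim t_n^{-1}\log|u_n|\leq0$ along the ultrafilter. For $j\leq r$, let $x_j=(f_j(y_n))\in\R^*$. Distinct monomials in $x=(x_1,\ldots,x_r)$ have distinct growth rates. Thus the $x_j$ are algebraically independent, and $x_j\mapsto e^{\kappa_jt}$ embeds the ordered field $\R(x)$ into the germs of functions at $t=+\infty$. Let $R_0$ be the real closure of $\R(x)$ in $\R^*$. Each positive element of $R_0$ lies between two positive real multiples of some $x^\nu$ with $\nu\in\Q^r$. Hence $\mathcal{O}\cap R_0$ is the proper subring of elements bounded by a real number.

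By a theorem of Cherlin and Dickmann \cite{CD83}, the theory of real closed fields with a proper convex valuation ring is model complete. The statement
\[\text{there is a point $y$ of $Y$ such that $f_j(y)x^{-\nu_j}$ is a unit of $\mathcal{O}$ for $1\leq j\leq q$}\]
holds in $\R^*$, and so it holds in $R_0$. Take such a point $y\in R_0^N$. Its coordinates lie in $\R[x,\vartheta,1/\Delta]$, where $\vartheta\in R_0$ is integral over $\R[x]$, with minimal polynomial $Q$, and $\Delta\in\R[x]$ is a non-zero multiple of the discriminant of $Q$. The ordered embedding into germs extends to $\R(x,\vartheta)$, sending $\vartheta$ to a real root of $Q$.

One monomial $x^\nu$ of $\Delta$ has strictly larger weight $\langle\nu,\omega_0\rangle$ than the others. Hence, for a small ball $U$ around $\omega_0$ and a large $t_0$, the function $|\Delta(e^{u_1},\ldots,e^{u_r})|$ is at least a constant times $|e^{\langle\nu,u\rangle}|$ on the convex tube
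\[D:=\{u\in\CC^r:\operatorname{Re}(u)\in tU\text{ for some }t>t_0\}.\]
With $x=e^u$, the roots of $Q$ are then distinct holomorphic functions on $D$. They are permuted by translations in $2\pi\sqrt{-1}\,\Z^r$, so they are periodic under $2\pi\sqrt{-1}\,m\Z^r$ for some $m\geq1$. One of them agrees with $\vartheta$ along $u=t\omega_0$, and being a simple root, it is real on all of $D\cap\R^r$. In this way $y$ becomes a periodic holomorphic function on $D$, which is real on $D\cap\R^r$ and satisfies $\|y(u)\|\leq e^{C\|\operatorname{Re}(u)\|}$. Define $y_\omega(t):=y(t\omega)$.

For a polynomial $P$, we have an absolutely convergent Laurent expansion
\[P(y(u))=\sum_{\nu\in m^{-1}\Z^r}c_\nu e^{\langle\nu,u\rangle}\quad\text{on $D$.}\]
Assume that its support $S=\{\nu:c_\nu\neq0\}$ is non-empty. Cauchy's estimates give $\langle\nu,\omega\rangle\leq C_P$ for all $\nu\in S$ and $\omega\in U$. As $U$ is open, for each $\omega\in U$ there is an $\epsilon>0$ with $\langle\nu,\omega'\rangle\leq C_P-\epsilon\|\nu\|$ for all $\nu\in S$ and all $\omega'$ near $\omega$. Therefore
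\[\chi_P(\omega):=\max_{\nu\in S}\langle\nu,\omega\rangle\]
is a finite convex function, and locally the maximum of finitely many linear forms. If $\omega$ is irrational, the maximum is attained at a unique $\nu$, and $P(y_\omega(t))\sim c_\nu e^{t\langle\nu,\omega\rangle}$ by dominated convergence. This proves (i).

The exponent which is dominant at $\omega_0$ stays dominant nearby. Apply this to the $f_j$ and to finitely many polynomials whose signs define $Y$, and shrink $U$ accordingly. The eventual signs of these polynomials along $y_\omega$ are then the same as along $y_{\omega_0}$, so $y_\omega(t)\in Y$ for large $t$. Since $f_j(y_{\omega_0}(t))\asymp e^{\kappa_jt}$, we also get (ii).
\end{proof}

\subsection{The size of the bottom row}

For $\rho\in\FF$, write $\rho(g_j)=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, and define
\[N_j(\rho):=a^2+b^2+c^2+d^2,\qquad P_j(\rho):=c^2+d^2.\]
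These are positive polynomial functions of $\rho$. If $\partial\rho(\xi)=\infty$, then the bottom row is about as small as the determinant allows.

\begin{lemma}\label{lemrow}
Let $Y\subseteq\FF$, and assume that $\partial\rho(\xi)=\infty$ on $Y$. There is a rational function $M$, whose denominator has no zero on $Y$, such that
\[1\leq N_j(\rho)P_j(\rho)\leq M(\rho)\quad\text{for all $\rho\in Y$ and all $j\geq0$.}\]
\end{lemma}
\begin{proof}
The lower bound is the Cauchy--Schwarz inequality applied to $ad-bc=1$.

Fix distinct points $\xi_1,\xi_2\in\Gamma\xi\setminus\{\xi\}$. For $n=1,2$, the geodesic from $\xi_n$ to $\xi$ is asymptotic to $\ell$, so it passes within a bounded distance of every $g_jo$. Hence the pairs $(g_j^{-1}\xi,g_j^{-1}\xi_n)$ lie in a compact set of pairs $(x,x')$ with $x\in\mathcal{K}$ and $x'\neq x$. A point of $\mathcal{K}$ is aperiodic, so it is not the endpoint of a gap in the limit set, and $\Gamma\xi$ accumulates at it from both sides. By compactness, there is a finite set $E\subset\Gamma\xi$, containing $\xi_1$ and $\xi_2$, such that each of the two arcs between $g_j^{-1}\xi$ and $g_j^{-1}\xi_n$ contains two points of $E$, for all $j$ and $n$.

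Give $\PP(\R)$ the metric $|\det(u,u')|$, where $u,u'$ are unit vectors representing the two points. Let $\delta=\delta(\rho)$ be the least distance between distinct points of $\partial\rho(E)$. Since $\partial\rho$ preserves the cyclic order, the points $\partial\rho(g_j^{-1}\xi)$ and $\partial\rho(g_j^{-1}\xi_n)$ are at distance at least $\delta$.

Let $A=\rho(g_j)^{-1}$, let $u_0=(1,0)^{\mathsf T}$, and let $u_n$ be a unit vector representing $\partial\rho(\xi_n)$. As $u_0$ represents $\partial\rho(\xi)$,
\[\delta\,\|Au_0\|\,\|Au_n\|\leq|\det(Au_0,Au_n)|=|\det(u_0,u_n)|\leq1.\]
Every unit vector is a combination of $u_1,u_2$ with coefficients of size at most $1/\delta$. Thus both columns of $A$ have norm at most $2\delta^{-2}\|Au_0\|^{-1}$. Since $\|Au_0\|^2=P_j$, we get $N_jP_j\leq8\delta^{-4}$.

Finally, $\partial\rho(g\xi)=\rho(g)\infty$ on $Y$, so the squared distances between distinct points of $\partial\rho(E)$ are non-vanishing rational functions of $\rho$. Take $M$ to be $8$ times the sum of the inverse fourth powers of these distances.
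\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{mainthm2}]
Suppose that a sequence in $Y$ converges to $\lambda$, and give $\lambda$ the corresponding transverse measure. Let $\alpha_1$ be a non-peripheral simple closed geodesic, and let $\alpha_2$ be its image under the pseudo-Anosov map. By \ref{F5},
\[i(\lambda,\alpha_2)=\Lambda\, i(\lambda,\alpha_1)\neq0,\qquad\text{with }\Lambda\notin\Q.\]
Extend these to a family $\alpha_1,\ldots,\alpha_q$ as in \ref{F3}, and apply Lemma \ref{lemperturb} to $f_j(\rho)=\Tr^2\rho(\alpha_j)$. By \ref{F2}, for each irrational $\omega\in U$ there is a measured lamination $\mu_\omega$ with
\[\chi_{\Tr^2\rho(g)}(\omega)=i(\mu_\omega,g)\quad\text{for all $g\in\Gamma$,}\]
and $\mu_{\omega_0}=\lambda$ by \ref{F3}. Extend $\chi$ to quotients of polynomials by subtraction. Lemma \ref{lemrow} gives
\begin{equation}\label{eqtrop}
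0\leq\chi_{N_j}(\omega)+\chi_{P_j}(\omega)\leq\chi_M(\omega)<\infty\quad\text{for all $j$ and all irrational $\omega\in U$.}
\end{equation}

We claim that $\chi_{N_j}(\omega_0)$ is bounded above independently of $j$. Take non-commuting hyperbolic elements $\gamma,\gamma'\in\Gamma$. For all $\rho\in\FF$, the images of $1,\gamma,\gamma',\gamma\gamma'$ are a basis of the $2\times2$ matrices. The entries of $\rho(g_j)$ are therefore linear combinations of the four traces $\Tr\rho(bg_j)$, for $b\in\{1,\gamma,\gamma',\gamma\gamma'\}$. The coefficients are rational functions of $\rho$ which do not depend on $j$, and whose denominators have no zero on $\FF$. Now $bg_j$ is represented by a fixed loop, followed by a segment of a leaf and a subarc of $\tau$. Hence $i(\lambda,bg_j)$ is bounded, and the claim follows.

Fix an irrational $\omega\in U$ such that $\omega'=2\omega_0-\omega$ is also irrational, which is true of almost all $\omega\in U$. By \eqref{eqtrop} and the convexity of $\chi_{P_j}$,
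\begin{align*}
\chi_{N_j}(\omega)&\leq\chi_M(\omega)-\chi_{P_j}(\omega)\\
&\leq\chi_M(\omega)+\chi_{P_j}(\omega')-2\chi_{P_j}(\omega_0)\\
&\leq\chi_M(\omega)+\chi_M(\omega')+2\chi_{N_j}(\omega_0),
\end{align*}
where the last line also uses $\chi_{N_j}(\omega')\geq0$. Since $\Tr^2\rho(g_j)\leq2N_j(\rho)$, the numbers $i(\mu_\omega,g_j)$ are bounded independently of $j$.

This forces $i(\mu_\omega,\lambda)=0$. Indeed, by minimality there is a sequence of $j\to\infty$ with $e_j\to e_0$. Along it, the closed geodesic of $g_j$ follows longer and longer segments of the leaf more and more closely. If $\lambda$ crossed the support of $\mu_\omega$, then every leaf would pass near that crossing with bounded gaps, and $i(\mu_\omega,g_j)$ would tend to infinity.

As $\lambda$ is minimal, filling, and uniquely ergodic, $\mu_\omega$ is a multiple of $\lambda$. Therefore
\[\chi_{f_2}(\omega)=\Lambda\,\chi_{f_1}(\omega)\]
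for almost all $\omega\in U$. Both $\chi_{f_1}$ and $\chi_{f_2}$ are non-zero linear forms with rational coefficients, so this contradicts $\Lambda\notin\Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Suppose that $\xi$ is an algebraic aperiodic simple point. Make the reduction of Section \ref{secreduce}, and conjugate $\Gamma$ by a matrix with real algebraic entries so that $\xi=\infty$. The set $Y$ given by Proposition \ref{mainprop} contradicts Theorem \ref{mainthm2}.
\end{proof}

\begin{remark}
The argument is not effective, and does not give transcendence measures like those in \cite{Sim26}. It also uses the topology of the surface in an essential way. In particular, we do not extend the more general criterion in Theorem 0.1 of \cite{MS26}, on quasi-geodesics with long repetitions, to non-arithmetic groups.
\end{remark}

\section{Explicit examples}\label{secex}

When $\Gamma\backslash\HH$ is a torus with one end, Theorem \ref{mainthm} becomes a statement about continued fractions.

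\begin{example}\label{exsturm}
Let $a,b$ be positive real algebraic numbers with $ab|a-b|\geq2$, and let $c_1,c_2,\ldots$ be any Sturmian sequence on $\{a,b\}$. Then
\[\xi=[c_1;c_1,c_2,c_2,c_3,c_3,\ldots]=c_1+\cfrac{1}{c_1+\cfrac{1}{c_2+\cfrac{1}{c_2+\cdots}}}\]
is transcendental.
\end{example}
\begin{proof}
Let
\[A=\left(\begin{matrix}a&1\\1&0\end{matrix}\right)^2,\qquad B=\left(\begin{matrix}b&1\\1&0\end{matrix}\right)^2.\]
We compute
\[\Tr(ABA^{-1}B^{-1})=2-\det(AB-BA)=2-a^2b^2(a-b)^2\leq-2.\]
Thus $A,B$ freely generate a discrete group $\Gamma$, and $\Gamma\backslash\HH$ is a torus with one cusp or funnel (see \cite{Gol03}). The Christoffel words in $A,B$ belong to free bases, so they represent simple closed geodesics. Every prefix of a Sturmian sequence begins a cyclic shift of a Christoffel word. The corresponding matrices have negative repelling points, and their attracting points tend to $\xi>0$. A limit of their axes is a simple geodesic ending at $\xi$. The infinite word in $A,B$ which defines $\xi$ is reduced and not eventually periodic, so $\xi$ is aperiodic, and Theorem \ref{mainthm} applies.
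\end{proof}

The choice $(a,b)=(1,2)$ gives the modular torus, and recovers the case mentioned at the start of the paper. The choice $(a,b)=\left(\frac12,\frac{1+\sqrt{65}}{4}\right)$ also has $ab|a-b|=2$, so $\Gamma$ is again a lattice. Here $\Tr(A)=9/4$ is not an algebraic integer, and $\Gamma$ is not arithmetic.

\end{document}
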